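\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DontPrintSemicolon
\SetKwProg{Procedure}{Procedure}{}{}
\setlist{itemsep=1pt}
\newcommand{\tO}{\widetilde O}
\newcommand{\dist}{\operatorname{dist}}

\title{Incremental Approximate Maximum Flow in\\ $\tO(m)+n^{1+o(1)}$ total update time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain a $(1+\epsilon)$-approximate maximum $s$-$t$ flow in a directed, capacitated $n$-vertex graph under $m$ edge insertions in expected total time $(\tO(m)+n^{1+o(1)})/\epsilon$. Whenever $m\ge n^{1+\delta}$ for a constant $\delta>0$, the amortized update time is $\operatorname{polylog}(n)/\epsilon$ and the algorithm can be made deterministic. The best previous bound for directed graphs was $m^{o(1)}/\epsilon$, at every density. The method also solves static maximum flow and minimum-cost flow exactly in $\tO(m)+n^{1+o(1)}$ expected time.
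\end{abstract}

\section{Introduction}

Maximum flow is a basic primitive of combinatorial optimization, and its complexity determines that of many matching, connectivity and partitioning problems. In directed graphs with polynomially bounded capacities, it can be solved in $\tO(m+n^{1.5})$ time~\cite{BLL21} and in $m^{1+o(1)}$ time~\cite{CKLPPS22}, where $\tO(\cdot)$ hides polylogarithmic factors in $n$. The first bound is near-linear for $m\ge n^{1.5}$. The overhead in the second exceeds every power of $\log n$.

In the incremental setting, edges arrive one at a time. Unweighted graphs admit an exact algorithm whose amortized update time is proportional to the final flow value $F^*$~\cite{Hen97,GK21}, and polynomial update time is necessary for exact algorithms under the OMv conjecture~\cite{HKNS15,Dah16}. Goranci and Henzinger~\cite{GH22} maintained a $(1+\epsilon)$-approximation in directed, unweighted graphs in $m^{1/2+o(1)}\epsilon^{-1/2}$ amortized time. After further progress~\cite{BLS23,BCK24}, Chen, Kyng, Liu, Meierhans and Probst Gutenberg~\cite{CKLMP24} reached $m^{o(1)}/\epsilon$ in directed, capacitated graphs, and noted that this dependence on $\epsilon$ is optimal under OMv. To our knowledge, the smallest overhead to date is $\exp(O(\log^{20/21}m\log\log m))$, due to Kyng, Meierhans, Probst Gutenberg and Sulser~\cite{KMPS26}. Goranci, Henzinger, R\"acke and Sricharan~\cite{GHRS26} asked whether polylogarithmic update time is possible. They obtained total time $\tO(m+nF^*/\epsilon)$ in undirected, unweighted graphs, and Kravchenko and Probst Gutenberg~\cite{KP26} obtained $\tO_\epsilon(n^2)$ in undirected, capacitated graphs. Both results rest on cut sparsification, which is unavailable in general directed graphs.

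We give a framework that confines the subpolynomial overhead to a term depending only on $n$. It uses a static object that we call a \emph{bundling}: a sparse graph that embeds into a given graph with multiplicity $D$, and into which most of the given graph embeds back (Definition~\ref{def:bundling}). Throughout, $D$ is the smallest power of two that is at least $\exp(\log^{0.999}n)$.

\begin{theorem}\label{thm:framework}
Let $G$ be an initially empty, directed $n$-vertex graph that receives $m$ edges with polynomially bounded integer capacities and costs, and let $K\in[D,n]$. Suppose that we have
\begin{enumerate}
\item[\textup{(a)}] a deterministic fully dynamic distance oracle for undirected, unweighted $n$-vertex graphs with stretch and query time $\tO(1)$, update time $\tO(K)$ and initialization time $\tO(nK)$, which reports approximate shortest paths in $\tO(1)$ time per edge, and
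\item[\textup{(b)}] an algorithm that, given a multiset $U$ of edges on a vertex set $X$, computes in $\tO(|U|)$ time a bundling of quality $\tO(1)$ that covers all but $K|X|$ edges.
\end{enumerate}
Then, for any given threshold, we can output an integral circulation of cost at most the threshold as soon as one exists, in $\tO(m+nK^2)$ total time. For any $\epsilon\in(0,1]$, we can maintain a $(1+\epsilon)$-approximate maximum $s$-$t$ flow in $\tO((m+nK^2)/\epsilon)$ total time.
\end{theorem}

For (a) we use the oracle of Haeupler, Long and Saranurak~\cite{HLS24} (cf.\ Theorem~\ref{thm:oracle}), which allows $K=n^{o(1)}$. For (b) we give a deterministic construction with $K=n^{1/L+o(1)}$ for any constant $L$ (cf.\ Theorem~\ref{thm:detbundle}) and a Las Vegas construction with $K=n^{o(1)}$ (cf.\ Theorem~\ref{thm:randbundle}). Substituting these into Theorem~\ref{thm:framework} gives our main result.

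\begin{theorem}\label{thm:main}
Let $G$ be an initially empty, directed $n$-vertex graph that receives $m$ edges with polynomially bounded integer capacities, let $s,t$ be two vertices, and let $\epsilon\in(0,1]$. A $(1+\epsilon)$-approximate maximum $s$-$t$ flow can be maintained
\begin{enumerate}
\item[\textup{(i)}] in $(\tO(m)+n^{1+o(1)})/\epsilon$ expected total time, by a Las Vegas algorithm that works against an adaptive adversary, and
\item[\textup{(ii)}] deterministically in $\tO((m+n^{1+\delta})/\epsilon)$ total time for every constant $\delta>0$, where the hidden power of $\log n$ depends on $\delta$.
\end{enumerate}
The value of the flow and the flow on any edge can be queried in $O(1)$ time.
\end{theorem}

The thresholded part of Theorem~\ref{thm:framework} is exact. With all costs and the threshold equal to $-1$, it detects the first directed cycle. With a binary search over the threshold, it solves static minimum-cost flow, which extends the range of near-linear algorithms from $m\ge n^{1.5}$ to $m\ge n^{1+\delta}$.

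\begin{corollary}
Incremental cycle detection, and static maximum flow and minimum-cost flow with polynomially bounded integer data, can be solved exactly in $\tO(m)+n^{1+o(1)}$ expected time, and deterministically in $\tO(m+n^{1+\delta})$ time for every constant $\delta>0$.
\end{corollary}

Several of our ingredients come from earlier work. Minimizing a barrier by min-ratio cycles, and testing edges against short paths in a sparse graph, are from~\cite{CKLPPS22,BLS23,CKLMP24}. Giving extra weight to about $n$ important constraints goes back to Vaidya~\cite{Vai96} and to Lee and Sidford~\cite{LS14}. We choose these constraints using several spanners at once, as in~\cite{ADKKP16}, and maintain each spanner greedily~\cite{ADDJS93,BSS22}. What is new is a way of running the barrier method in which the min-ratio cycle data structure performs only $n^{1+o(1)}$ operations plus a subpolynomially small fraction of $m$.

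We do not remove the term $n^{1+o(1)}$, and for the sparsest graphs the bound of~\cite{KMPS26} remains better. Total time $\tO(m)$ for constant $\epsilon$ at all densities would, by $O(\log n)$ runs on residual graphs, give a near-linear static maximum flow algorithm for all directed graphs. That problem remains open.

\section{Preliminaries}

Graphs may have parallel edges, and the input graph has no loops. We assume that $n$ is large and that $m$ is polynomial in $n$. We also assume that $m$ is known, as we can restart whenever the number of edges doubles. Arithmetic operations have unit cost. Walks may traverse edges backwards. When costs or gradients are summed along a walk, a backward edge counts with a negative sign.

\paragraph{Flows and Circulations.}
Let $G=(V,E)$ have capacities $u_e$ and costs $c_e$. A \emph{circulation} is a vector $f\in\mathbb R^E$ that conserves flow at every vertex. It is \emph{feasible} if $0\le f_e\le u_e$ for all $e$, and its cost is $\sum_e c_ef_e$. Theorem~\ref{thm:framework} refers to feasible circulations. For $y\in\mathbb R^V$ and $e=(v,v')$, let $\nabla_e y=y_{v'}-y_v$. Every circulation satisfies $\sum_e f_e\nabla_e y=0$. A feasible $s$-$t$ flow is \emph{$(1+\epsilon)$-approximate} if its value is at least the maximum value divided by $1+\epsilon$.

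\paragraph{Residual Graphs and Rounding.}
The residual graph $G_f$ of a feasible circulation $f$ contains each edge $e$ with capacity $u_e-f_e$ and cost $c_e$, and its reverse with capacity $f_e$ and cost $-c_e$. Edges of capacity zero are omitted. The minimum cost in $G$ equals the cost of $f$ plus the minimum cost in $G_f$.

\begin{lemma}[\cite{KP15}]\label{lem:KP}
Given a circulation on $m$ edges with arbitrary costs, one can round every entry up or down in $O(m\log n)$ time and obtain an integral circulation of no larger cost.
\end{lemma}

\paragraph{Min-Ratio Cycles.}
We refer to the following data structure as \emph{the solver}. Its numerical inputs, and the inverses of its lengths, are polynomially bounded.

\begin{theorem}[{\cite[Section 3]{CKLMP24}}]\label{thm:solver}
For some $Q=\exp(O(\log^{167/168}n\log\log n))$ and any $\tau\ge1$, there is a deterministic data structure that stores an $n$-vertex multigraph with lengths $\ell_h>0$, gradients $g_h$, costs $c_h$ and flows $f_h$, and supports the following operations.
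\begin{itemize}
\item Insert an edge with zero flow; delete an edge and return its flow; return $\sum_h c_hf_h$.
\item \textup{\textsc{ApplyCycle}}: either certify that $\sum_h g_h\Delta_h\ge-\sum_h\ell_h|\Delta_h|$ for every circulation $\Delta$, or add to $f$ a circulation $\Delta$ with $\sum_h\ell_h|\Delta_h|\le\tau$ and $\sum_h g_h\Delta_h\le-\tau/Q$. In the second case, report a set of edges that contains every $h$ for which $\ell_hf_h$ has changed by more than $\tau$ since $h$ was inserted or last reported.
\end{itemize}
Initialization takes $nQ$ time, each operation takes amortized time $Q$, and each successful \textup{\textsc{ApplyCycle}} reports amortized at most $Q$ edges.
\end{theorem}

This is the solver of \cite[Theorem 3.8]{CKLMP24}. The interface stated there omits deletions, which that application does not need. The min-ratio cycle data structure underneath it \cite[Definition 3.1]{CKLMP24} allows arbitrary insertions and deletions, and the flow on a deleted edge is read in the same way as the flow on a reported edge. Note that $D$ exceeds every fixed power of $Q\log n$.

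\paragraph{Distance Oracles.}
We use the following oracle with $\varepsilon_0=(\log\log n)^{-c'}$ for a small constant $c'>0$. Its stretch is then $O(\log n)$ and its update time is $n^{o(1)}$.

\begin{theorem}[\cite{HLS24}]\label{thm:oracle}
For some constant $c>0$ and any $\varepsilon_0\in[\log^{-c}n,1]$, there is a deterministic fully dynamic distance oracle for undirected graphs with stretch $2^{\operatorname{poly}(1/\varepsilon_0)}$, update time $O(n^{\varepsilon_0})$ and query time $O(\varepsilon_0^{-4}\log\log n)$. It is initialized on a graph of size $m_0$ in $O(m_0^{1+\varepsilon_0})$ time, and it reports an approximate shortest path in additional time linear in the number of its edges.
\end{theorem}

\paragraph{Bundlings.}
Edge directions play no role in the next definition.

\begin{definition}\label{def:bundling}
A \emph{bundling} of a multigraph $U$ is a multigraph $B$ on the same vertices, whose edges are called \emph{bundles}, together with two families of walks. Each bundle has $D$ walks in $U$ between its endpoints, called its \emph{strands}. Some edges of $U$ are \emph{covered}, and each of these has a walk in $B$ between its endpoints, called its \emph{route}. The bundling has \emph{quality} $P_0$ if all strands and routes have length at most $P_0$, the strands together traverse each edge of $U$ at most $P_0$ times, and the routes together traverse each bundle at most $P_0D$ times.
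\end{definition}

Loops of $U$ are covered by empty routes. Bundles that are loops can be discarded, so we assume that all strands are nonempty.

\section{A Framework for Incremental Flows in Near-Linear Time}

This section proves Theorem~\ref{thm:framework}. Let $M=m+nK^2$. Most of the work goes into the following lemma.

\begin{lemma}\label{lem:core}
Under assumptions \textup{(a)} and \textup{(b)}, for any $\Gamma\ge1$ there is an algorithm with total time $\tO(M)$ that processes insertions until it stops. When it stops, it outputs a feasible integral circulation of cost at most $-\Gamma/4$. It stops no later than the first insertion after which a feasible circulation of cost at most $-\Gamma$ exists.
\end{lemma}

We minimize the cost plus a logarithmic barrier. Giving this problem directly to the solver would cost $Q$ for every change to an edge, and we avoid this with two components.

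The first is a graph of virtual edges called \emph{springs}, which is all that the solver sees. A typical spring represents the $D$ strands of a bundle. It can carry flow in either direction and pays a quadratic penalty for doing so. An edge of $G$ is compared once with a short walk of springs between its endpoints, and can be ignored while these springs exist. When a spring carries much flow, we move this flow to its strands and remove it. The penalty that disappears pays for revisiting the $\tO(D)$ edges that relied on the spring.

A bundling may leave $Kn$ edges uncovered, and an uncovered edge of large capacity may hide a large improvement. The second component is therefore a family of spanners whose edges, called \emph{rails}, are pieces of capacity split off from edges of $G$. A rail earns a bonus for keeping its flow away from its bounds. The bonus pays for updating the distance oracles, and the total bonus is small because spanners are sparse.

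\paragraph{Parameters.}
Let $P\ge\log n$ be the polylogarithmic number given by Lemma~\ref{lem:load} below, and put
\[
\theta=P^{-2},\quad \zeta=P^{-7},\quad \eta=P^{-11},\quad J=4/\eta,\quad W=4PK,\quad \tau=\frac{\theta\eta D}{20Q}.
\]
Then $W\ge D$ and $\tau\ge Q^3$. Let $R=M\log^c n$ for a sufficiently large constant $c$. We multiply all costs by $R/\Gamma$, so that from now on $\Gamma=R$. Let $C\ge1$ be a polynomial bound on the capacities and the absolute values of the scaled costs, and let $\xi=1/(8mC^2)$. The \emph{scales} are the $O(\log n)$ numbers $\xi,2\xi,4\xi,\dots$ that are at most $C$. The barrier is
\[
b(x)=-\ln\max\{x,\xi\}+\lambda+\lambda^2/2,\qquad\text{where }\lambda=\max\{0,1-x/\xi\}.
\]
It is convex and decreasing on all of $\mathbb R$, and $b''(x)=1/\max\{x,\xi\}^2$.

\paragraph{The Data Structure.}
An \emph{element} is an edge or a rail. Each element $a$ has an explicitly stored flow $x_a$, a convex function $\phi_a$ and a \emph{radius} $r_a$. We call $\phi_a'(x_a)$ its gradient. From time to time an element is \emph{reset}, and its creation counts as a reset.
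\begin{itemize}
\item An \emph{edge} $e$ has a current capacity $u_e\ge2\xi$, which is its original capacity minus the capacities of its rails. Its function is $\phi_e(x)=c_ex+b(x)+b(u_e-x)$. Its radius is the value that $\max\{\xi,\min\{x_e,u_e-x_e\}\}$ had at its last reset.
\item A \emph{rail} $a$ of scale $\rho>\xi$ is parallel to a \emph{parent} edge $e$. It has cost $c_a=c_e$, capacity $u_a=4W\rho$, radius $W\rho$, and
\[
\phi_a(x)=c_ex+8W\Bigl(\bigl(\tfrac{x}{W\rho}-2\bigr)^2-1\Bigr).
\]
It has \emph{expired} if $|x_a-2W\rho|\ge W\rho$.
\item The rails of scale $\xi$ are \emph{auxiliary}. They have no parent and never expire. Their radius is $W\xi$, and $\phi_a(x)=8W(x/(W\xi))^2$.
\end{itemize}
The rails of scale $\rho$ are partitioned into graphs $H_{\rho,1},\dots,H_{\rho,J}$. Each is stored, without directions, in a distance oracle of stretch $\alpha=\tO(1)$. Each $H_{\xi,i}$ is a fixed spanning star, initially with zero flow, and the other graphs are initially empty.

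A \emph{spring} $h$ is a directed virtual edge with a scale $\rho$, a multiplicity $\mu_h\in\{D,W\}$, a fixed cost $c_h$, and a flow $z_h\in\mathbb R$ that is initially zero. We put
\[
k_h=\eta\mu_h\rho,\qquad \ell_h=\theta/\rho,\qquad w_h=k_h\ell_h=\theta\eta\mu_h,\qquad \psi_h(z)=c_hz+w_h(z/k_h)^2 .
\]
There are two kinds of springs.
\begin{itemize}
\item Each rail has one parallel \emph{rail spring} of the same scale. Here $\mu_h=W$, and $c_h$ is the gradient of the rail at its last reset.
\item A \emph{bundle spring} has $\mu_h=D$. It comes with $D$ strands, which are walks of elements from its tail to its head. When it is created, we sum the gradients along each strand and let $c_h$ be a median of these sums. We label $D/2$ strands with sum at most $c_h$ as \emph{low}, and the others, whose sums are at least $c_h$, as \emph{high}.
\end{itemize}
The pair $(x,z)$ is always a circulation on the elements and springs. The potential and its estimate are
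\[
\Phi=\sum_a\phi_a(x_a)+\sum_h\psi_h(z_h),\qquad \Phi^-=\sum_a\phi_a(x_a)+\sum_hc_hz_h\le\Phi .
\]

We store $z_h$ as $\tilde z_h+p_h+f_h$. Here $\tilde z_h$ is the value of $z_h$ at the last \emph{refresh} of $h$, $p_h$ is the flow that we have pushed explicitly since then, and $f_h$ is the flow added by the solver. The solver holds $h$ with length $\ell_h$, cost $c_h$ and gradient $g_h=\psi_h'(\tilde z_h)$. We refresh $h$, by deleting and reinserting it in the solver, when the solver reports it or when $\ell_h|p_h|>\tau$. The spring \emph{snaps} if $|z_h|\ge k_h/2$ at a refresh. Since $\tau/\ell_h\le k_h/(20Q)$, a spring that has not snapped satisfies $|z_h|\le k_h$. We maintain $\Phi^-$, querying the solver's cost only after the solver has changed.

Finally, every edge $e$ has two \emph{jobs}. The scale of its \emph{fine} job is the largest scale that is at most $r_e$. The scale of its \emph{coarse} job is the largest scale that is at most $\max\{\xi,\min\{r_e,u_e/(16W)\}\}$. A job either waits in a queue or belongs to a \emph{batch}. Following Bentley and Saxe~\cite{BS80}, for each type and scale we keep slots $0,1,\dots,\lceil\log_2m\rceil$, and slot $i$ holds at most one batch, built from at most $2^i$ jobs. A job in a batch is \emph{covered} if it has a route, which is now a walk of springs of its scale from the tail of its edge to the head.

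\paragraph{The Algorithm.}
There are four procedures, which are combined in Algorithm~\ref{alg:main}.

\medskip\noindent
$\textsc{Test}(e,\pi,\rho)$ receives a walk $\pi$ from the tail of $e$ to its head, consisting of at most $P$ springs of scale $\rho\le r_e$. The test \emph{passes} if
\begin{equation}\label{eq:test}
|\phi_e'(x_e)-c(\pi)|\le 1/(4\rho).
\end{equation}
Otherwise we make a \emph{step}: we push $\rho/16$ units around the closed walk formed by $e$ and the reverse of $\pi$, decreasing $x_e$ if $\phi_e'(x_e)>c(\pi)$ and increasing it otherwise. We then mark $e$ and call \textsc{Cleanup}.

\medskip\noindent
$\textsc{Connect}(e,\rho)$ receives a coarse job of scale $\rho$. For $\sigma=\xi,2\xi,\dots,\rho$ in this order, and for $i=1,\dots,J$, it queries the distance between the endpoints of $e$ in $H_{\sigma,i}$. If the estimate is at most $2\alpha\log_2n$, it retrieves a path, makes it simple, and calls it $\pi_{\sigma,i}$. We identify a path of rails with the path of their springs. If all queries succeed, the procedure returns $\pi_{\rho,1}$.

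Suppose instead that the first failure occurs in $H_{\sigma,i}$. Then $\sigma>\xi$, and hence $r_e\ge\sigma$ and $u_e\ge16W\sigma$. We call $\textsc{Test}(e,\pi_{\sigma/2,j},\sigma/2)$ for $j=1,\dots,J$, and return as soon as one test fails. If all pass, we make a \emph{promotion}:
\begin{enumerate}
\item Add to $H_{\sigma,i}$ a rail with parent $e$, and subtract $4W\sigma$ from $u_e$. If $x_e$ was at most half of the old capacity, the rail starts with zero flow. Otherwise it takes $4W\sigma$ units of flow from $x_e$.
\item Change the flow on the rail to $2W\sigma$, and restore conservation by pushing $2W\sigma/J$ units, in the appropriate direction, on the springs of each path $\pi_{\sigma/2,j}$.
\item Create the spring of the new rail, mark $e$, and call \textsc{Cleanup}.
\end{enumerate}

\noindent
$\textsc{Build}(j)$ receives a job $j$ from the queue, say of scale $\rho$. Among the slots of its type and scale, it finds the smallest $i$ such that $j$ and the jobs now in slots $0,\dots,i$ number at most $2^i$. It collects these jobs, discards their routes, declares their batches \emph{dismantled}, and calls \textsc{Cleanup}. The collected jobs form a new batch in slot $i$. A job whose edge is marked during the construction is discarded by \textsc{Cleanup} and takes no further part.

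If the jobs are fine, we compute a bundling of their edges and create a spring of scale $\rho$ for each bundle. At most $Kn$ jobs stay uncovered.

If the jobs are coarse, we first call \textsc{Connect} for each of them, so that each remaining job has a path of rails. We then work in rounds. Let $U$ be the set of jobs of the batch that are not yet covered.
\begin{enumerate}
\item Call a vertex \emph{busy} if it lies on at least $W$ paths of jobs in $U$. The \emph{ends} of a job are the part of its path before the first busy vertex and the part after the last one. If the path has no busy vertex, all of it counts as an end.
\item Return to the queue every job whose ends contain a rail that has been retired since its path was found. Cover each remaining job without a busy vertex by its own path.
\item Represent each other job by a \emph{projected edge} between its first and last busy vertex. This edge stands for the walk formed by the two ends and the edge of the job. Compute a bundling of the projected edges, and create a spring of scale $\rho$ for each bundle, expanding its strands into walks of elements.
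\item Cover each job whose projected edge is covered. Its route consists of the springs of its two ends and the route of the projected edge.
\end{enumerate}
There are at most $(P+1)|U|/W\le|U|/(2K)$ busy vertices, so each round at least halves $U$. After $O(\log n)$ rounds, all coarse jobs in the batch are covered.

For both types, we finish by calling \textsc{Test} on the route of each covered job that is still in the batch when its turn comes.

\medskip\noindent
$\textsc{Cleanup}$ removes springs. Before a spring $h$ is removed, it is \emph{settled}, which means that its flow is moved to elements. A rail spring moves its flow to its rail. A bundle spring splits its flow equally among $D/8$ \emph{eligible} strands, using low strands if $z_h\ge0$ and high strands otherwise. A strand is \emph{broken} once one of its elements has been marked. It is eligible if it was unbroken after the previous \textsc{Cleanup}, or has been created since, and it avoids the edge, if any, whose step or promotion caused the current call. The \emph{drift} of an element is the total absolute amount that settlements have moved through it since its last reset. The procedure applies the following rules until neither has any effect.
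\begin{itemize}
\item Mark each element $a$ whose drift exceeds $\zeta r_a$, each rail whose spring has been removed, and the parent of each marked rail.
\item Settle and remove each spring that has snapped, belongs to a marked rail, belongs to a dismantled batch, or has at least $D/4$ broken strands. Move every job whose route uses it from its batch to the queue.
\end{itemize}
Afterwards, each marked rail that has expired is \emph{retired}: it is deleted, and its capacity and flow are added to those of its parent. Then all remaining marked elements are reset and unmarked. A rail that is reset gets a new spring. An edge that is reset gets a new radius, its two jobs are discarded, and two new jobs enter the queue.

\begin{algorithm}[ht]
\caption{Incremental search for a cheap circulation}\label{alg:main}
\Procedure{\textup{\textsc{Insert}$(e)$}}{
Create the element $e$ with $x_e=0$ and put its two jobs in the queue\;
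\While{\textup{true}}{
\eIf{\textup{the queue is nonempty}}{
Take a job $j$ from the queue and call $\textsc{Build}(j)$\;
}{
\lIf{\textup{the solver is unchanged since its last certificate}}{\Return}
Call \textsc{ApplyCycle}\;
\lIf{\textup{it returns a certificate}}{\Return}
Refresh the reported springs and call \textsc{Cleanup}\;
}
}
}
\end{algorithm}

After creating an edge and after each \textsc{Cleanup}, the algorithm checks whether $\Phi^-\le-R/2$. If so, it stops and outputs the circulation of Lemma~\ref{lem:round} below.

\paragraph{Invariants.}
Let $N$ be the number of times that a job has entered the queue so far.

\begin{lemma}\label{lem:load}
One can choose $P=\tO(1)$, independently of $\theta,\zeta,\eta,J$ and $W$, such that the following hold.
\begin{enumerate}
\item[\textup{(1)}] All paths $\pi_{\sigma,i}$, routes and strands have length at most $P$.
\item[\textup{(2)}] The strands of the current springs traverse each edge at most $P$ times and each rail at most $PW$ times.
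\item[\textup{(3)}] Each spring $h$ lies on at most $P\mu_h$ current routes. Each retired rail makes \textup{\textsc{Build}} return at most $PW$ jobs to the queue.
\item[\textup{(4)}] The calls to \textup{\textsc{Build}} collect at most $PN$ jobs in total, and all strands ever created have total length at most $PN$.
\end{enumerate}
Moreover, at any time there are $\tO(n)$ rails, and $\sum_h\mu_h=\tO(M)$.
\end{lemma}

\begin{proof}
Part (1) follows from (a) and (b). There are $O(\log^2n)$ batches at any time, each built from $O(\log n)$ bundlings. In any round, a rail in the ends of some job has an endpoint that is not busy, so it lies in the ends of fewer than $W$ jobs. Together with the quality of the bundlings, this gives (2) and (3). For the last claim of (3), note that a retired rail affects only the batch under construction when it is retired.

If \textsc{Build} uses a slot $i>0$, then by minimality more than $2^{i-1}$ of the at most $2^i$ collected jobs come from lower slots or from the queue. A job moves up $O(\log n)$ times before it next enters the queue. Thus $O(N\log n)$ jobs are collected, and (4) follows.

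A rail is added to $H_{\sigma,i}$ only if its endpoints are at distance more than $2\log_2n$. Hence each of the $O(J\log n)$ graphs has girth more than $2\log_2n$, and so has $O(n)$ edges. The rail springs thus have total multiplicity $\tO(nW)$. Every strand contains an edge, so by (2) the bundle springs have total multiplicity at most $Pm$.
\end{proof}

Call a state \emph{clean} if no spring has snapped, each element $a$ has drift at most $\zeta r_a$, and each bundle spring has fewer than $D/4$ broken strands. Each \textsc{Cleanup} ends in a clean state. Each step, promotion or cycle of the solver starts in a clean state and is followed by \textsc{Cleanup}. It changes each $z_h$ by at most $k_h$: the amounts are at most $P\rho/16$, $\eta W\sigma/2$ and $\tau/\ell_h$, respectively. Hence $|z_h|\le2k_h$ always. Settlement is also well defined, since at least $D/2-D/4-P\ge D/8$ low strands are eligible, and likewise for high strands.

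\begin{lemma}\label{lem:settle}
The drift of an element $a$ never exceeds $2\zeta r_a$. Between consecutive resets, settlements change its gradient by at most $32\zeta/\rho$, where $\rho$ is its scale if $a$ is a rail, and any scale at most $r_a$ if $a$ is an edge. Settling and removing a spring $h$ increases $\Phi$ by at most
\[
w_h\bigl(64P^{-4}-(z_h/k_h)^2\bigr).
\]
\end{lemma}

\begin{proof}
An eligible strand of a spring of scale $\rho$ consists of rails of scale $\rho$ and edges of radius at least $\rho$. None of them has been reset since the spring was created, and their flows have changed only through settlements. The strand receives at most $2k_h/(D/8)=16\eta\rho$ units. A rail receives at most $2\eta W\rho$ units from its own spring. No spring is created while \textsc{Cleanup} applies its rules, so by Lemma~\ref{lem:load}(2) one call adds at most $18P\eta r_a\le\zeta r_a$ to the drift of $a$. This proves the first claim.

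For a rail, $\phi_a''=16/(W\rho^2)$. For an edge,
\begin{equation}\label{eq:curv}
\phi_e''(x)\le 3/r_e^2\quad\text{whenever $x$ is within $r_e/10$ of the flow at the last reset.}
\end{equation}
The second claim follows.

By the choice of low or high strands, a settlement would increase $\sum_a\phi_a$ by at most $c_hz_h$ if all gradients kept the values they had when $h$ was created. The true increase exceeds this by at most $2k_h\cdot P\cdot32\zeta/\rho=64P^{-4}w_h$. Subtracting $\psi_h(z_h)$ proves the last claim.
\end{proof}

A rail has not expired when it is reset. By the bound on its drift, the flow on a non-auxiliary rail $a$ therefore always lies in $[0,u_a]$.

\paragraph{Correctness.}
The next two lemmas compare $\Phi$ with the minimum cost. Their $\tO(M)$ terms depend on $R$ only through $\log(1/\xi)=O(\log n)$. We can therefore choose $R$ so that both terms are less than $R/4$.

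\begin{lemma}\label{lem:cert}
When \textup{\textsc{Insert}} returns, every feasible circulation in $G$ has cost at least $\Phi-\tO(M)$.
\end{lemma}

\begin{proof}
By the solver's certificate, there is no negative cycle when each spring has weight $\ell_h+g_h$ forwards and $\ell_h-g_h$ backwards. Hence some $y\in\mathbb R^V$ satisfies $|g_h-\nabla_hy|\le\ell_h$ for all $h$. As $|\tilde z_h|<k_h/2$, this gives $|c_h-\nabla_hy|\le2\ell_h$. The queue is empty, and every covered job has passed its test. By \eqref{eq:test} and Lemma~\ref{lem:settle}, if $a$ is an edge with a covered job of scale $\rho$, or a rail of scale $\rho$, then
\begin{equation}\label{eq:centered}
|\phi_a'(x_a)-\nabla_ay|\le\frac{1/4+32\zeta+2P\theta}{\rho}\le\frac1{3\rho}.
\end{equation}
Put $\gamma_a=c_a-\nabla_ay$ for edges and non-auxiliary rails. These elements partition the capacities of $G$, so every feasible circulation costs at least $\sum_a\min\{0,u_a\gamma_a\}$. Since $(x,z)$ is a circulation,
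\[
\Phi=\sum_a\bigl(\phi_a(x_a)-x_a\nabla_ay\bigr)+\sum_h\bigl(\psi_h(z_h)-z_h\nabla_hy\bigr).
\]
We bound the contribution of each spring and element to $\Phi-\sum_a\min\{0,u_a\gamma_a\}$.

A spring contributes at most $3w_h$. A non-auxiliary rail has $|\gamma_a|=O(1/\rho)$ by \eqref{eq:centered}, so it contributes $O(W)$. An auxiliary rail with flow $\nu W\xi$ contributes at most $-8W\nu^2+W|\nu|\le W$. By Lemma~\ref{lem:load}, these terms sum to $\tO(M)$.

Now consider an edge, and drop the subscript $e$ from $x,u,\gamma$. It contributes
\begin{equation}\label{eq:gap}
\max\{\gamma x,-\gamma(u-x)\}+b(x)+b(u-x).
\end{equation}
By symmetry assume $x\le u/2$. Let $r=\max\{x,\xi\}\le u-x$ and $\lambda=\max\{0,1-x/\xi\}$. Then $\phi_e'(x)=c_e-(1+\lambda)/r+1/(u-x)$, and $|r-r_e|\le\zeta r_e$.

Suppose first that the fine job is covered or that both jobs have the same scale. All coarse jobs are covered, so \eqref{eq:centered} holds with $\rho>r_e/2$, and its right side is at most $1/r$. Thus
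\[
\frac{\lambda}{r}-\frac1{u-x}\le\gamma\le\frac{2+\lambda}{r}.
\]
If $\lambda\le2$, then $|x|\le r$ and the maximum in \eqref{eq:gap} is at most $4$. If $\lambda>2$, then $x=-(\lambda-1)\xi$ and $\gamma\ge(\lambda-1)/\xi$. The maximum is then $\gamma x\le-(\lambda-1)^2$, and $-(\lambda-1)^2+\lambda+\lambda^2/2\le4$. In both cases \eqref{eq:gap} is at most $O(\log n)$.

Otherwise the fine job is uncovered, and the coarse job has a smaller scale $\rho$. Then $\rho>u/(32W)$ and $\xi\le\rho\le r_e/2\le x$. Hence \eqref{eq:centered} gives $|\gamma|\le2/\rho$, and \eqref{eq:gap} is at most $64W+O(\log n)$. There are $O(Kn\log^2n)$ such edges, so the total is $\tO(m+nKW)=\tO(M)$.
\end{proof}

\begin{lemma}\label{lem:round}
When the algorithm stops, we can compute in $\tO(M)$ time a feasible integral circulation in $G$ of cost at most $\Phi^-+\tO(M)\le-R/4$.
\end{lemma}

\begin{proof}
The state is clean. Settle all springs, as in a single \textsc{Cleanup}. By Lemmas~\ref{lem:load} and~\ref{lem:settle}, this leaves a circulation $x$ on the elements with $\sum_a\phi_a(x_a)\le\Phi^-+\tO(M)$. Add the flow of each non-auxiliary rail to its parent. We obtain a circulation $f$ on $G$ and the auxiliary rails, which we now regard as edges of capacity and cost zero. With $u^0$ denoting original capacities, define
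\[
\hat c(f)=\sum_ec_ef_e+\frac{1}{2\xi}\sum_e\dist(f_e,[0,u^0_e]).
\]
If $d=\dist(x,[0,u])$, then $b(x)+b(u-x)\ge d/(2\xi)-2\ln C$. This is clear for $d=0$. For $x=-d<0$, it follows from $b(-d)\ge d/\xi$ and $b(u+d)\ge-\ln C-d$, and the other side is symmetric. Each non-auxiliary rail has a feasible flow and satisfies $\phi_a(x)\ge c_ax-8W$. Each auxiliary rail satisfies $\phi_a(x)\ge|x|/(2\xi)-W$. Hence $\hat c(f)\le\Phi^-+\tO(M)\le-R/4$.

Each term of $\hat c$ is linear between consecutive integers. Lemma~\ref{lem:KP} thus makes $f$ integral without increasing $\hat c(f)$. If the total violation of the capacities were now $d\ge1$, we would have $\hat c(f)\ge-mC^2-Cd+d/(2\xi)>0$. So $f$ is feasible and vanishes on the auxiliary rails.
\end{proof}

If \textsc{Insert} returns without stopping, then $\Phi\ge\Phi^->-R/2$. By Lemma~\ref{lem:cert}, no feasible circulation then has cost at most $-R$. Together with Lemma~\ref{lem:round}, this proves the guarantees of Lemma~\ref{lem:core} other than the time bound.

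\paragraph{Running Time.}
We first record how the remaining operations change the potential.

\begin{lemma}\label{lem:progress}
A step decreases $\Phi$ by at least $1/128$, a promotion by at least $W$, and a successful \textup{\textsc{ApplyCycle}} by at least $\tau/(2Q)$. Retiring a rail does not increase $\Phi$, and inserting an edge increases it by $O(\log n)$.
\end{lemma}

\begin{proof}
In a step, the linear terms give a decrease of at least $1/64$. By \eqref{eq:curv}, the curvature of $\phi_e$ costs at most $3/512$. The quadratic term of a spring has slope at most $4\theta/\rho$, so these terms cost at most $P\theta/4$. The net decrease is at least $1/128$.

In a promotion, both $x_e$ and $u_e-x_e$ are at least $(1-\zeta)\sigma>\xi$, so $|\phi_e'(x_e)-c_e|\le3/(2\sigma)$. The tests have passed, and hence $|c_e-c(\pi_{\sigma/2,j})|\le2/\sigma$ for all $j$. The linear terms therefore increase by at most $4W$. The quadratic terms of the at most $JP$ springs involved increase by at most $JP\cdot4\theta\eta W\le W$. The smaller of $x_e$ and $u_e-x_e$ is unchanged, and the larger is at most halved, which costs at most $\ln2$. The new rail contributes $-8W$, so the net decrease is at least $W$.

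While the solver adds a circulation $\Delta$, we have $\ell_h|z_h-\tilde z_h|\le3\tau$, and so $|\psi_h'(z_h)-g_h|\le6\tau\ell_h/w_h\le\ell_h/(2Q)$. Thus $\Phi$ changes by at most $-\tau/Q+\tau/(2Q)$.

An expired rail has $\phi_a(x_a)\ge c_ex_a$. Merging it into its parent decreases neither $x_e$ nor $u_e-x_e$, and $b$ is decreasing. Finally, a new edge contributes $b(0)+b(u_e)=O(\log n)$.
\end{proof}

Removing a spring may lose a little potential, and it may cause further removals. The next lemma shows that the gains dominate these losses. Define
\begin{align*}
A&=\#\text{steps}+W\cdot\#\text{promotions}+\textstyle\sum_{h\text{ snapped}}\mu_h,\\
Z&=\#\text{markings of edges}+W\cdot\#\text{markings of rails}.
\end{align*}

\begin{lemma}\label{lem:count}
Over the whole run, $A$, $Z$ and $N$ are $\tO(M)$, and \textup{\textsc{ApplyCycle}} succeeds $\tO(MQ/\tau)$ times.
\end{lemma}

\begin{proof}
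Each strand is used in at most one settlement, in which it carries at most $16\eta\rho$ units. To mark an edge because of its drift thus takes at least $\zeta/(16\eta)=P^4/16$ traversals by strands. For a rail whose spring has not snapped, it takes at least $WP^4/16$ traversals. By Lemma~\ref{lem:load}(4), there are at most $PN$ traversals in total. Any other marking of a rail is caused by a snap. Any other marking of an edge is caused by a step, a promotion, or the marking of a rail. Hence
\[
Z\le2A+32N/P^3 .
\]
By Lemma~\ref{lem:load}(2), at most $PZ$ strands break, so at most $4PZ/D$ springs are removed because of broken strands. Jobs enter the queue when an edge is inserted or marked, or for the reasons counted in Lemma~\ref{lem:load}(3). Springs of dismantled batches lie on no routes. Therefore
\[
N\le2m+O(P^2)(A+Z).
\]
Since $P$ is large, the two inequalities give $N=O(m+P^2A)$ and $Z=O(m+A)$.

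The springs removed so far have total multiplicity at most $PN+Z$. The terms $64P^{-4}w_h$ of Lemma~\ref{lem:settle} thus sum to at most
\[
64P^{-4}\,\theta\eta\,(PN+Z)=\theta\eta\cdot O(m+A/P).
\]
On the other hand, a snapped spring has $w_h(z_h/k_h)^2\ge\theta\eta\mu_h/4$. By Lemma~\ref{lem:progress}, snaps, steps and promotions together gain at least $\theta\eta A/4$. Initially $\Phi=0$. If the solver has applied $I$ cycles, then after any \textsc{Cleanup}
\[
\Phi\le O(m\log n)-\frac{\theta\eta A}{8}-\frac{I\tau}{2Q}.
\]
As long as the algorithm does not stop, $\Phi>-R/2$, and so $A=\tO(M)$ and $I=\tO(MQ/\tau)$. Between two checks of the stopping rule there is at most one step, promotion or cycle, and at most one \textsc{Cleanup}. By Lemma~\ref{lem:load}, the last such interval adds $\tO(M)$ to $A$. The bounds on $N$ and $Z$ follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
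Only the time bound remains. \textsc{Build} spends $\tO(1)$ time per collected job, including oracle queries, bundlings and tests. With lists of the strands through each element and of the routes through each spring, all calls to \textsc{Cleanup} take $\tO(N+Z)$ time outside the solver and the oracles. The oracles take $\tO(nK)$ time to initialize. They receive at most $2A/W$ updates, each of cost $\tO(K)$.

It remains to count the operations of the solver. We create and remove $\tO(n+M/D)$ springs. The sum of $\ell_h$ times the amount pushed on $h$ is at most $1$ in a step and at most $W$ in a promotion, so explicit pushes cause at most $A/\tau$ refreshes. Successful cycles and the refreshes they cause number $\tO(MQ^2/\tau)$. Every unsuccessful call to \textsc{ApplyCycle} follows one of these operations. Each operation takes amortized time $Q$, and $K\ge D\ge\tau\ge Q^3$, so the total is $\tO(M)$. There are polynomially many pushes, each of polynomial size, so all inputs to the solver are polynomially bounded, as required.
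\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
Let $T$ be the threshold, which we may take to be a polynomially bounded integer. We keep a feasible integral circulation $f$, initially zero. While $\Gamma=\sum_ec_ef_e-T$ is positive, we run Lemma~\ref{lem:core} on $G_f$, inserting first its at most $2m$ current edges and then the new edges of $G$. While this run has not stopped, $G$ has no feasible circulation of cost at most $T$. When it stops, we add its output to $f$ and start again. Each restart multiplies the integer $\Gamma$ by at most $3/4$, so there are $O(\log n)$ runs. The total time is $\tO(M)$.

For maximum flow, give all edges cost zero and add an edge from $t$ to $s$ with cost $-1$ and sufficiently large capacity. We store an integral flow of value $F$, initially zero, and run the thresholded algorithm with $T=-\lfloor(1+\epsilon)F\rfloor-1$. Until it produces an output, the stored flow is $(1+\epsilon)$-approximate. When it does, we store the new flow and restart on the current graph. Each restart raises $F$ to an integer above $(1+\epsilon)F$, so there are $O(\epsilon^{-1}\log n)$ restarts. The flow is stored explicitly, so queries take $O(1)$ time.
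\end{proof}

The analysis holds for any valid bundlings, however they are chosen. If the algorithm in (b) is Las Vegas, our output is therefore always correct, and the time bounds hold in expectation against any adversary.

\section{Computing Bundlings}

This section gives two algorithms for assumption (b). Both repeatedly replace two edges with a common endpoint by one edge between their other endpoints, so as to confine the graph to smaller and smaller sets of vertices. Both also use the hypercube $\{0,1\}^q$, in which the \emph{bit-fixing path} from $x$ to $y$ corrects the differing coordinates from left to right. For a fixed $y$, the paths from all $2^q$ points $x$ use an edge in direction $i$ exactly $2^{i-1}$ times if its first $i-1$ coordinates agree with $y$, and otherwise not at all. For a uniformly random $y$, they thus use every edge once in expectation.

\paragraph{A Deterministic Algorithm.}
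Fix a constant integer $L\ge1$, let $\beta=\lceil n^{1/L}\rceil$, and write $D=2^q$. Number the vertices $0,\dots,n-1$. A \emph{$j$-block} is a maximal set of vertices $v$ with the same value of $\lfloor v/\beta^j\rfloor$. By induction on $j\le L$, we handle multigraphs $U$ on $X$ in which each edge lies inside a $j$-block, and leave at most $K_j|X|$ edges uncovered. The case $j=L$ includes all multigraphs. For $j=0$ all edges are loops, and $K_0=0$.

For $j\ge1$, orient the edges arbitrarily. For each vertex $v$ and each $(j-1)$-block, divide the edges from $v$ into this block into \emph{groups} of exactly $D$, leaving fewer than $D$ over. This leaves at most $\beta D|X|$ edges in total. Index the edges of a group as $vv_x$ with $x\in\{0,1\}^q$. For each hypercube edge $xx'$, add the edge $v_xv_{x'}$ to a new multigraph $U'$, where it stands for the walk $v_x,v,v_{x'}$. Each edge of $U$ is used by at most $q$ edges of $U'$, and each edge of $U'$ lies in a $(j-1)$-block.

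Recursively compute a bundling $B'$ of $U'$, say of quality $P'$. Call a group \emph{good} if all its edges in $U'$ are covered. We will cover all edges of good groups, which gives $K_j=D(\beta+K_{j-1})$.

For each good group $g$ we choose a \emph{head} $y\in\{0,1\}^q$. Let $\omega_x$ be the walk in $B'$ from $v_x$ to $v_y$ obtained by concatenating the routes along the bit-fixing path from $x$ to $y$. Let $\lambda_g(h,y)$ count the traversals of a bundle $h$ by these $D$ walks, and let $\bar\lambda_g(h)$ be its average over $y$. Put $\Lambda=qP'D$. By the length of the walks and the property of bit-fixing paths above,
\[
\lambda_g(h,y)\le\Lambda\qquad\text{and}\qquad\sum_g\bar\lambda_g(h)\le P'D\le\Lambda/2 .
\]
We choose the heads using exponential prices, as in online routing~\cite{AAFPW97}. Each bundle starts with price $p_h=1$. For each good group in turn, choose the $y$ that minimizes $\sum_hp_h\lambda_g(h,y)$, and multiply each $p_h$ by $1+\lambda_g(h,y)/\Lambda$. After we price the routes of the group, the objective is a sum of $q$ terms, each depending on a prefix of $y$. We can therefore find the minimizer in $\tO(D)$ time. Prices only grow, so the final prices $p_h^*$ satisfy
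\[
\sum_hp_h^*-|B'|\le\sum_g\sum_hp_h^*\,\frac{\bar\lambda_g(h)}{\Lambda}\le\frac12\sum_hp_h^* .
\]
Hence $p_h^*\le2|B'|$. Since $1+a\ge2^a$ on $[0,1]$, all chosen walks together traverse each bundle at most $\Lambda\log_2(2|B'|)=\tO(D)$ times.

The output consists of $B'$ and one new bundle $vv_y$ for each good group. The route of $vv_x$ is the new bundle followed by the reverse of $\omega_x$. The new bundle has one strand for each $x$, namely $vv_x$ followed by $\omega_x$, where each traversal of a bundle of $B'$ is replaced by one of its $D$ strands, taken in cyclic order. Each strand of $B'$ is thereby used $\tO(1)$ times. Finally, we expand all edges of $U'$ into walks in $U$. All lengths and congestions are polynomial in $P'$ and $\log n$. The recursion has constant depth, so we obtain the following.

\begin{theorem}\label{thm:detbundle}
For every constant $L$, a deterministic algorithm computes in $\tO(|U|)$ time a bundling of $U$ of quality $\tO(1)$ that covers all but $O(n^{1/L}D^L)|X|=n^{1/L+o(1)}|X|$ edges. The hidden powers of $\log n$ depend on $L$.
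\end{theorem}

\paragraph{A Randomized Algorithm.}
With randomness we lose only a constant factor per level, so we can afford $L=\lceil\log\log n\rceil$ levels. The construction adapts the hierarchy of random graphs of Ghaffari, Kuhn and Su~\cite{GKS17}. Let $\beta=n^{O(1/L)}$ be a power of two with $\beta^L\ge|U|$, and let $S=\beta D$.

Saranurak and Wang~\cite{SW19} partition the vertices of a graph with $m'$ edges, with high probability and in $\tO(m'/\varphi)$ time, into parts that induce subgraphs of conductance at least $\varphi$, with $O(\varphi m'\log^3m')$ edges between parts. We set aside the loops of $U$, apply this with $\varphi=1/\log^4n$, and repeat on the edges between parts. This partitions the edges into expanders, with each vertex in $O(\log n)$ of them. We treat each expander $Y$ separately, with degrees measured in $Y$.

Call a vertex \emph{heavy} if its degree is at least $S$. If heavy vertices account for less than half of the total degree, we leave $Y$ uncovered. Otherwise we cover all edges between heavy vertices. In either case at most $S|V(Y)|$ edges stay uncovered. Give each heavy vertex $v$ a number $n_v$ of \emph{ports}, with $\deg(v)/S\le n_v\le4\deg(v)/S$, so that the total is a power of two, say $2^q$. Then $2^q\le\beta^L$. We may assume $q\ge1$, since otherwise there is nothing to cover. Identify the ports with $\{0,1\}^q$ and create $S$ \emph{demands} for each hypercube edge. We will connect the two ports of each demand by a short walk in $Y$. Put
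\[
d_j=4^jqS\qquad\text{and}\qquad \nu_j=8\cdot64^L\cdot16^{-j}qS,
\]
so that $\nu_0=\tO(S)$ and $\nu_j\ge8d_j$ for $j\le L$.

First, each port generates $\nu_0$ outgoing \emph{links}. To generate a link, run a lazy random walk of length $\Theta(\varphi^{-2}\log n)$ from the vertex of the port. If it ends at a heavy vertex $v$, accept it with probability $n_vS/(4\deg(v))$ and make a uniformly random port of $v$ its head. Repeat until a walk is accepted. Up to an arbitrarily small inverse-polynomial error, the endpoint of a walk is distributed in proportion to degree. Thus each attempt succeeds with constant probability, and we may treat the heads as independent uniform ports. With high probability, $O(\log n)$ attempts suffice for every link. Then $\tO(\deg(v))$ walks start at each vertex $v$, so by stationarity each edge of $Y$ is traversed $\tO(1)$ times in expectation. By a Chernoff bound, the same holds with high probability.

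We now move the two ends of each demand along links until they meet. At level $j$, the ports are partitioned into equal blocks, and we maintain three properties.
\begin{itemize}
\item Both ends of each demand are in the same block, and each port holds at most $d_j$ ends.
\item Each port has $\nu_j$ unused outgoing links, each a concatenation of $2^j$ original links.
\item Conditioned on the choices revealed so far, the heads of these links are independent and uniform in the block of their tail.
\end{itemize}
These hold at level $0$, with a single block. To advance, split each block into $\beta'$ equal sub-blocks, where $\beta'$ is the smaller of $\beta$ and the block size. Each demand picks a random sub-block of its block, and we reveal the sub-block containing the head of each link. Since $d_j/\beta'\ge D$, Chernoff bounds show that, with high probability, each port has at most $2d_j/\beta'\le\nu_j/(4\beta')$ ends destined for each sub-block of its block, and at least $\nu_j/(2\beta')$ links into it. Move each end along its own link. Pair up $\nu_j/(4\beta')$ of the remaining links, and turn each pair into a new link that follows the first backwards and the second forwards.

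The new positions of the ends, and both endpoints of the new links, are independent and uniform in their sub-blocks. In expectation, a port receives at most $2d_j$ ends and is the tail of $\nu_j/8$ new links. With high probability these numbers are at most $d_{j+1}$ and at least $\nu_{j+1}$. We discard surplus links without revealing their heads, and the three properties hold at level $j+1$.

After at most $L$ levels, the blocks are single ports. Every demand is then connected by fewer than $2^{L+1}=\tO(1)$ original links, and no link is used twice. Divide the $S$ walks of each hypercube edge into $\beta$ bundles of $D$ strands.

To define the routes, assign the edges at each heavy vertex to its ports, at most $S$ to each port. For each edge between heavy vertices, choose a random port and join the two ports of the edge to it by bit-fixing paths, as in Valiant and Brebner~\cite{VB81}. Each hypercube edge is used at most $S$ times in expectation, and $O(S)$ times with high probability. Spreading these uses evenly over its $\beta$ bundles puts $O(D)$ on each.

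The construction takes $\tO(2^q\nu_0)=\tO(|E(Y)|)$ time per expander. We can check the quality of the result and the number of uncovered edges in $\tO(|U|)$ time. We start again if the check fails or the time bound is exceeded. This proves the following.

\begin{theorem}\label{thm:randbundle}
A Las Vegas algorithm computes in $\tO(|U|)$ expected time a bundling of $U$ of quality $\tO(1)$ that covers all but $O(S\log n)|X|=n^{O(1/\log\log n)}|X|$ edges.
\end{theorem}

\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{ADKKP16} I.~Abraham, D.~Durfee, I.~Koutis, S.~Krinninger, and R.~Peng. On fully dynamic graph sparsifiers. In \emph{FOCS}, 2016.

\bibitem{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9, 1993.

\bibitem{AAFPW97} J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts. On-line routing of virtual circuits with applications to load balancing and machine scheduling. \emph{J. ACM}, 44(3), 1997.

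\bibitem{BS80} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1(4), 1980.

\bibitem{BSS22} S.~Bhattacharya, T.~Saranurak, and P.~Sukprasert. Simple dynamic spanners with near-optimal recourse against an adaptive adversary. In \emph{ESA}, 2022.

\bibitem{BCK24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. Incremental approximate maximum flow on undirected graphs in subpolynomial update time. In \emph{SODA}, 2024.

\bibitem{BLL21} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. In \emph{STOC}, 2021.

\bibitem{BLS23} J.~van den Brand, Y.~P. Liu, and A.~Sidford. Dynamic maxflow via dynamic interior point methods. In \emph{STOC}, 2023.

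\bibitem{CKLMP24} L.~Chen, R.~Kyng, Y.~P. Liu, S.~Meierhans, and M.~Probst Gutenberg. Almost-linear time algorithms for incremental graphs: Cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. In \emph{STOC}, 2024. arXiv:2311.18295.

\bibitem{CKLPPS22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

\bibitem{Dah16} S.~Dahlgaard. On the hardness of partially dynamic graph problems and connections to diameter. In \emph{ICALP}, 2016.

\bibitem{GKS17} M.~Ghaffari, F.~Kuhn, and H.-H. Su. Distributed MST and routing in almost mixing time. In \emph{PODC}, 2017.

\bibitem{GH22} G.~Goranci and M.~Henzinger. Incremental approximate maximum flow in $m^{1/2+o(1)}$ update time. arXiv:2211.09606, 2022.

\bibitem{GHRS26} G.~Goranci, M.~Henzinger, H.~R\"acke, and A.~R. Sricharan. Incremental approximate maximum flow via residual graph sparsification. \emph{ACM Trans. Algorithms}, 22(3), 2026.

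\bibitem{GK21} M.~Gupta and S.~Khan. Simple dynamic algorithms for maximal independent set, maximum flow and maximum matching. In \emph{SOSA}, 2021.

\bibitem{HLS24} B.~Haeupler, Y.~Long, and T.~Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. In \emph{FOCS}, 2024. arXiv:2402.18541.

\bibitem{Hen97} M.~Henzinger. A static 2-approximation algorithm for vertex connectivity and incremental approximation algorithms for edge and vertex connectivity. \emph{J. Algorithms}, 24(1), 1997.

\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

\bibitem{KP15} D.~Kang and J.~Payor. Flow rounding. arXiv:1507.08139, 2015.

\bibitem{KP26} E.~Kravchenko and M.~Probst Gutenberg. Partially-dynamic maximum flow in dense graphs. In \emph{ICALP}, 2026.

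\bibitem{KMPS26} R.~Kyng, S.~Meierhans, M.~Probst Gutenberg, and A.~Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.

\bibitem{LS14} Y.~T. Lee and A.~Sidford. Path finding methods for linear programming: Solving linear programs in $\tO(\sqrt{\mathrm{rank}})$ iterations and faster algorithms for maximum flow. In \emph{FOCS}, 2014.

\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: Faster, stronger, and simpler. In \emph{SODA}, 2019.

\bibitem{Vai96} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.}, 73, 1996.

\bibitem{VB81} L.~G. Valiant and G.~J. Brebner. Universal schemes for parallel communication. In \emph{STOC}, 1981.

\end{thebibliography}

\end{document}
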